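# One-Step Reweighting Gives Spectral Sparsifiers that Asymptotically Meet the Ramanujan Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spectral sparsifiers replace a weighted graph by a sparse subgraph with nearly the same Laplacian. Batson, Spielman and Srivastava showed that $4n/\varepsilon^2$ edges suffice for relative error $\varepsilon$ on $n$ vertices. This is twice the number with which a Ramanujan graph approximates the complete graph, and it has been open whether general graphs need the extra factor. We prove that they do not: every weighted graph has an $\varepsilon$-sparsifier with $\{2+o(1)\}n/\varepsilon^2$ edges, where $o(1)\to0$ as $\varepsilon\to0$, uniformly over graphs. The constant 2 is optimal. Our construction shares its two-stage outline with one-step estimation for clustered data. We start from any sparsifier whose size has the right order and apply one update that accounts for the clustering of edges at vertices. The sparsifier can be computed deterministically in polynomial time. We also show that the same size is attainable with all weighted degrees preserved exactly.

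## 1 Introduction

Cuts, electrical flows and random walks on a graph with edge weights $a$ are governed by its Laplacian $L_a$, defined by $f^TL_af=\sum_{uv}a_{uv}(f_u-f_v)^2$. An *$\varepsilon$-sparsifier* of $a$ is a nonnegative weighting $w$ of the same edges such that
$$(1-\varepsilon)L_a\preceq L_w\preceq(1+\varepsilon)L_a .$$
Its size is the number of edges with positive weight. The notion is due to Spielman and Teng (2011), and Spielman and Srivastava (2011) obtained size $O(n\log n/\varepsilon^2)$ by independent sampling.

Batson, Spielman and Srivastava (2012), hereafter BSS, reduced the size to $4n/\varepsilon^2$. They called their sparsifiers "twice-Ramanujan", because Ramanujan graphs (Lubotzky et al., 1988) approximate the complete graph with about $2n/\varepsilon^2$ edges. Srivastava and Trevisan (2018) proved that some graphs require $\{2-o(1)\}n/\varepsilon^2$ edges. They also showed that the constant 4 cannot be improved in an online model of vector sparsification that contains the BSS method. This left the optimal constant for graphs between 2 and 4.

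To close the gap, we use a two-stage outline suggested by the one-step strategy of Loewinger et al. (2025) for clustered regression. Their initial fit ignores within-cluster dependence, and so has the right rate but may be inefficient. A single update, whose coefficients are evaluated at that fit, then models the clusters and recovers the efficiency of the fully iterated estimator. By analogy, our observations are edges, and the edges at a vertex form a cluster. The BSS method treats edges as unrelated vectors, so it serves as the initial fit. Our update corrects each edge term by the estimating equations for the vertex degrees, with coefficients frozen at the initial fit. This halves the number of edges needed. We borrow the outline of their estimator and not its asymptotic theory. In particular, our update is a rounding found by minimization, and has no closed form.

Several other constructions attain size $O(n/\varepsilon^2)$ (Allen-Zhu et al., 2015; Lee and Sun, 2017; Reis and Rothvoss, 2020). Chu et al. (2018) introduced degree-preserving sparsifiers, and Jambulapati et al. (2024) and Lau et al. (2025) constructed them with $O(n/\varepsilon^2)$ edges. Chen et al. (2022) beat the Ramanujan constant for the weaker notion of cut sparsification on the complete graph. To our knowledge, no leading constant below 4 was known for spectral sparsification of general graphs.

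Our proof also uses ideas from discrepancy theory. The resolvent barrier comes from BSS. Finding directions of small curvature under linear constraints follows Pesenti and Vladu (2023) and Lau et al. (2025). Subtracting unspent variance from a barrier appears in Bansal et al. (2022), and its matrix form is suggested by Lehner (1999) and Marcus et al. (2015). We recall related potentials in recent algorithmic work on the Kadison–Singer problem, and claim no novelty for this device. The ingredients that yield the sharp constant are a decomposition of the edge vectors into cluster means and residuals, and a bound showing that the resolvent treats most adjacent clusters as orthogonal.

Section 2 describes the construction, Section 3 states the results, and Section 4 gives an application. The proofs are in the appendices.

## 2 Methods

We write $d_u(w)=\sum_vw_{uv}$ for weighted degrees and $\delta_u$ for coordinate vectors. Sums over $e=uv$ count each edge once, and sums over $u,v$ run over ordered pairs. For $G\succeq0$, let $\|z\|_G^2=z^TGz$. The construction has an accuracy parameter $\varepsilon$ and a slack parameter $\eta$, with $\varepsilon$ much smaller than $\eta$ (see Appendix B.1).

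### 2.1 Initial Fit

Let $a^{(0)}$ be an $\eta\varepsilon$-sparsifier of $a$ with at most $n/(\eta^3\varepsilon^2)$ edges, such as the BSS sparsifier. We first trim its dominant edges. Lemma A.1 gives weights $0\le c\le a^{(0)}$ that differ from $a^{(0)}$ on at most $n/\varepsilon$ edges and satisfy
$$c_{uv}\le\varepsilon\min(d_u,d_v),\qquad d_u:=d_u(c). \tag{1}$$
We keep $a^{(0)}-c$ as it is and sparsify $c$. If $c=0$, there is nothing more to do.

Let $E$ be the support of $c$, let $V=\{u:d_u>0\}$, and let $L=L_c$. Unless stated otherwise, the matrices below act on the range of $L$, whose dimension is at most $n$. The edge vectors
$$b_{uv}=L^{-1/2}(\delta_u-\delta_v)\qquad\text{satisfy}\qquad\sum_{e\in E}c_eb_eb_e^T=I .$$

### 2.2 One-Step Update

**Working cluster weights.** We divide each edge between its two endpoints. For $x\in(0,\infty)^V$, let
$$\pi_{uv}=c_{uv}\Big(\frac{x_u}{x_u+x_v}+\eta\Big),\qquad \pi_u=\sum_v\pi_{uv}.$$
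By Lemma A.2, we can choose $x$ so that
$$1\le x_u\pi_u\le(1+\eta)^2\qquad\text{for all }u\in V. \tag{2}$$
Define the cluster means, centered edge vectors and residuals by
$$m_u=\frac1{\pi_u}\sum_v\pi_{uv}b_{uv},\qquad q_{uv}=b_{uv}-m_u,\qquad r_{uv}=b_{uv}-m_u+m_v .$$

**Corrected edge terms.** We regard $\sum_ew_eb_eb_e^T$ as an estimator of $I$, and $d_u(w)-d_u=0$ as estimating equations. The one-step correction with working derivatives $m_um_u^T$ is
$$\sum_ew_eb_eb_e^T-\sum_u\{d_u(w)-d_u\}m_um_u^T=I+\sum_e(w_e-c_e)Y_e, \tag{3}$$
where
$$Y_{uv}=b_{uv}b_{uv}^T-m_um_u^T-m_vm_v^T .$$
When $w$ solves the degree equations, the corrected and uncorrected estimators agree. We may then analyze the terms $Y_e$ in place of $b_eb_e^T$. Their working variance is proportional to
$$Q_{uv}=\frac{\pi_{uv}}{c_{uv}}q_{uv}q_{uv}^T+\frac{\pi_{vu}}{c_{uv}}q_{vu}q_{vu}^T+\eta\, b_{uv}b_{uv}^T .$$

**Target weights.** For $e=uv$, let
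$$\ell_e=x_u+x_v+\frac{\eta n}{|E|c_e},\qquad t_e=\frac{\varepsilon^2}{\ell_e}.$$
We aim to round each weight to $0$ or $t_e$. Since $x_u+x_v\le2(x_u^2+x_v^2)/(x_u+x_v)$, equation (2) gives
$$\sum_e\frac{c_e}{t_e}\le\frac{2\sum_ux_u\pi_u+\eta n}{\varepsilon^2}\le(2+6\eta)\frac n{\varepsilon^2}. \tag{4}$$
This is the source of the constant 2.

Edges with $c_e\ge t_e$ keep their weight. On $E_1=\{e:c_e<t_e\}$ we set $w_e(s)=t_es_e$, so that $s^0_e=c_e/t_e$ represents $c$. Let $\mathcal P$ be the set of $s\in[0,1]^{E_1}$ such that
$$d_u\{w(s)\}=d_u\ \ (u\in V),\qquad \sum_{e\in E_1}s_e=\sum_{e\in E_1}s_e^0 . \tag{5}$$

**Criterion.** Put $A_e=t_eY_e/\varepsilon$ and $S_e=(1+7\eta)t_eQ_e$, and define
$$M_\pm(s)=(1+12\eta)I\mp\sum_{e\in E_1}(s_e-s_e^0)A_e-\sum_{e\in E_1}s_e(1-s_e)S_e .$$
On the open set where both matrices are positive definite, let $G_\pm=M_\pm^{-1}$ and
$$F_u^\pm=\pi_u\,m_u^TG_\pm m_u\ \ (u\in V),\qquad F_0^\pm=\frac1n\operatorname{tr}\{(\eta G_\pm)^{1+\eta}\}.$$
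Let $p$ be the least integer with $p\ge3$ and $(1+\eta)^p\ge2n+3$. The criterion is
$$\Psi(s)=\sum_\pm\sum_{j\in V\cup\{0\}}(F_j^\pm)^p+\frac1{|E|}\sum_{e\in E_1}s_e(1-s_e).$$
Let $\hat s$ minimize $\Psi$ over
$$\Omega=\{s\in\mathcal P:\ M_\pm(s)\succ0,\ \Psi(s)\le2n+3\}.$$
The updated sparsifier is
$$a^{(1)}=a^{(0)}+\{w(\hat s)-c\}. \tag{6}$$

## 3 Theory

Running times refer to exact real arithmetic, with real powers and symmetric eigendecompositions counted as elementary operations.

**Theorem 3.1.** *There are absolute constants $C,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, every weighted graph on $n$ vertices has an $\varepsilon$-sparsifier with at most*
$$\Big\{2+C\,\frac{\log\log(1/\varepsilon)}{\log(1/\varepsilon)}\Big\}\frac n{\varepsilon^2}$$
*edges. It can be found deterministically in time polynomial in $n$ and $1/\varepsilon$. There also exists an $\varepsilon$-sparsifier within this size bound that preserves every weighted degree.*

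The matching lower bound is due to Srivastava and Trevisan (2018), who used expanders of large girth. For completeness, we prove the following version in Appendix B.4.

**Proposition 3.2.** *For every $\gamma>0$, all sufficiently small $\varepsilon$, and all sufficiently large even $n$, every $\varepsilon$-sparsifier of $K_{n/2,n/2}$ has at least $(2-\gamma)n/\varepsilon^2$ edges.*

**Remark 3.3.** In terms of the average number $\bar d$ of edges at a vertex, the best error attainable for all graphs is therefore $\{2+o(1)\}/\sqrt{\bar d}$ as $\bar d\to\infty$. The BSS guarantee is $\{2\sqrt2+o(1)\}/\sqrt{\bar d}$. As in one-step estimation, the constant attained by the initial fit does not affect the final leading constant (Theorem B.5).

## 4 Application

Let $P$ be a reversible Markov chain on $n$ states with stationary distribution $\nu>0$. Take a degree-preserving sparsifier $w$ of the weights $\nu_uP_{uv}$, $u\ne v$, from Theorem 3.1. Set $P'_{uv}=w_{uv}/\nu_u$ for $u\neq v$, and $P'_{uu}=P_{uu}$.

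Because degrees are preserved, $P'$ is a reversible chain with the same stationary distribution and holding probabilities. It uses only $\{2+o(1)\}n/\varepsilon^2$ of the undirected transitions of $P$. By the Courant–Fischer theorem, every eigenvalue of $I-P'$ is within a factor $1\pm\varepsilon$ of the corresponding eigenvalue of $I-P$.

## 5 Discussion

Theorem 3.1 and the lower bound determine the leading constant of spectral sparsification for graphs. The result is asymptotic in $\varepsilon$. Its error term decays slowly and our $\varepsilon_0$ is extremely small, so we claim no practical gain over BSS at moderate accuracy.

We also do not prove the exact Ramanujan bound $2\sqrt{\bar d-1}/\bar d$ at a fixed degree. The slow rate comes from the exponent $1+\eta$ in $F_0^\pm$, which controls the large eigenvalues of the resolvent only weakly. A polynomial rate would require a stronger form of Lemma B.3.

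## Appendix A: Additional Method Details

### A.1 Trimming

The next lemma is a graph analogue of the coherence-reducing reweighting of Cohen et al. (2015).

**Lemma A.1.** *Given weights $a^{(0)}$, one can find in polynomial time weights $0\le c\le a^{(0)}$ that satisfy (1) and differ from $a^{(0)}$ on at most $n/\varepsilon$ edges.*

*Proof.* Let $J=\lceil1/\varepsilon\rceil$, and let $\tau_1>\dots>\tau_h$ be the distinct positive weights. Let $H_i$ be the graph of edges with weight at least $\tau_i$. Repeatedly delete from $H_i$ a vertex with fewer than $J$ remaining neighbors, and let $V_i$ be the set that survives. This is the largest set inducing minimum degree at least $J$ in $H_i$, so $V_1\subseteq\dots\subseteq V_h$. Put $\tau_{h+1}=0$ and $H_{h+1}=H_h$, and let $V_{h+1}$ contain all vertices.

Set $c_{uv}=\tau_i$ for the least $i$ such that $uv\in H_i$ and $u,v\in V_i$. If $i\le h$, each endpoint meets at least $J$ edges of $c$-weight at least $\tau_i$. This proves (1).

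Suppose that $c_{uv}=\tau_i<a^{(0)}_{uv}$. Then $uv\in H_{i-1}$, and its endpoints are not both in $V_{i-1}$. Charge the edge to the endpoint deleted first from $H_{i-1}$. That endpoint lies in $V_i\setminus V_{i-1}$, so each vertex is charged for only one value of $i$. It receives at most $J-1\le1/\varepsilon$ charges. ∎

### A.2 Cluster Weights

**Lemma A.2.** *A vector $x$ satisfying (2) exists and can be found in time polynomial in $n$ and $1/\eta$.*

*Proof.* Start from $x_u=1/(2d_u)$, where $x_u\pi_u<1$ for all $u$. While some $u$ has $x_u\pi_u<1$, multiply $x_u$ by $1+\eta$. This multiplies $x_u\pi_u$ by at most $(1+\eta)^2$ and increases no other $x_v\pi_v$. Hence the upper bound in (2) always holds.

Since $\pi_u\ge\eta d_u$, the coordinate $x_u$ is raised only while $x_u<1/(\eta d_u)$. This happens $O\{\eta^{-1}\log(2/\eta)\}$ times. ∎

## Appendix B: Theory

### B.1 Conditions

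In Appendix B.2 we assume the following.

(i) $0<\eta\le1/100$ and $0<\varepsilon\le\eta^{44/\eta}$.

(ii) The initial fit $a^{(0)}$ has at most $n/(\eta^3\varepsilon^2)$ edges.

Condition (i) implies $\xi:=\varepsilon^{\eta/4}\le\eta^{11}$. Condition (ii) plays the role of the rate condition on an initial estimator. It allows us to leave a small fraction of the initial edges unrounded.

### B.2 General Result

We first show that centering removes the between-cluster variance, and that the residuals are small.

**Lemma B.1.** *Let $K=\sum_ud_um_um_u^T$ and $R=\sum_ec_er_er_e^T$. Then*
$$\sum_ec_eQ_e=(1+3\eta)I-\sum_u\pi_um_um_u^T, \tag{7}$$
*and $\|K\|\le2/\eta$, $\|R\|\le6/\eta$ and $\operatorname{tr}R\le22\varepsilon n/\eta^2$.*

*Proof.* We have $\pi_{uv}+\pi_{vu}=(1+2\eta)c_{uv}$, and $m_u$ is a weighted mean. Therefore
$$0\preceq\sum_{u,v}\pi_{uv}q_{uv}q_{uv}^T=(1+2\eta)I-\sum_u\pi_um_um_u^T .$$
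This gives (7). Since $\pi_u\ge\eta d_u$, it also gives $\|K\|\le(1+2\eta)/\eta$. By Cauchy–Schwarz, $R\preceq3I+3K$, and so $\|R\|\le6/\eta$.

For the trace, note that (1) implies
$$\sum_{u,v}\frac{c_{uv}^2}{d_ud_v}\le\varepsilon n. \tag{8}$$
Let $D=\operatorname{diag}(d_u)$ act on $\mathbb R^V$, and let $N=L^{1/2}D^{-1}L^{1/2}$ act on the range of $L$. The eigenvalues of $N$ are the nonzero eigenvalues of $D^{-1/2}LD^{-1/2}$. Thus (8) gives $\operatorname{tr}\{(I-N)^2\}\le\varepsilon n$.

Let $\rho_u=\sum_v(\pi_{uv}/\pi_u)\delta_v$. Then $L^{1/2}m_u=\delta_u-\rho_u$, and hence $L^{1/2}r_{uv}=\rho_u-\rho_v$. Using $\pi_{uv}/\pi_u\le2c_{uv}/(\eta d_u)$ and (8), we obtain
$$\operatorname{tr}(RN)=\sum_{e=uv}c_e\|D^{-1/2}(\rho_u-\rho_v)\|^2\le2\sum_ud_u\|D^{-1/2}\rho_u\|^2\le\frac{8\varepsilon n}{\eta^2}.$$
Finally, $I\preceq(I-N)^2+2N$, so
$$\operatorname{tr}R\le\|R\|\,\varepsilon n+2\operatorname{tr}(RN)\le22\varepsilon n/\eta^2.\qquad∎$$

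**Lemma B.2.** *The set $\Omega$ is compact and contains $s^0$. For $s\in\Omega$, the weighting $w(s)$ is a $(1+12\eta)\varepsilon$-sparsifier of $c$, and*
$$\|m_u\|_{G_\pm}^2\le(1+\eta)x_u,\qquad\operatorname{tr}(G_\pm^{1+\eta})\le2n/\eta. \tag{9}$$

*Proof.* We have $s_e^0t_e=c_e$ and $(1+7\eta)(1+4\eta)\le1+12\eta$. Thus (7) gives
$$M_\pm(s^0)\succeq(1+12\eta)I-(1+7\eta)\sum_ec_eQ_e\succeq\eta I+\sum_u\pi_um_um_u^T .$$
It follows that every $F_j^\pm(s^0)\le1$, so $s^0\in\Omega$.

On $\Omega$, the choice of $p$ forces $F_j^\pm\le1+\eta$. Together with (2) and $(1+\eta)\eta^{-\eta}\le2$, this gives (9). The trace bound keeps the eigenvalues of $M_\pm$ away from zero. Hence $\Omega$ is closed, and it is clearly bounded.

Since $M_\pm\succ0$ and $S_e\succeq0$, we have $\|\sum_e(s_e-s_e^0)A_e\|\le1+12\eta$. By (3) and (5),
$$L^{-1/2}L_{w(s)}L^{-1/2}-I=\varepsilon\sum_{e\in E_1}(s_e-s_e^0)A_e .$$
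As $L_{w(s)}$ vanishes on the kernel of $L$, the sparsifier claim follows. ∎

Call an edge $e=uv$ *good at $s$* if, for both signs,
$$\|r_e\|_{G_\pm}^2+|m_u^TG_\pm m_v|\le\eta^3\ell_e .$$

**Lemma B.3.** *At every $s\in\Omega$, all but at most $\eta n/\varepsilon^2$ edges are good.*

*Proof.* Fix a sign. Split the spectral decomposition of $G$ as $G=G'+G''$, where $G'$ contains the eigenvalues that are at most $\varepsilon^{-1/4}$. By (9),
$$\operatorname{tr}G''\le\varepsilon^{\eta/4}\operatorname{tr}(G^{1+\eta})\le2\xi n/\eta .$$
Lemma B.1 then gives
$$\sum_ec_e\|r_e\|_G^2\le\varepsilon^{-1/4}\operatorname{tr}R+\|R\|\operatorname{tr}G''\le34\,\xi n/\eta^2 .$$
For the cross terms, observe that
$$\sum_{u,v}d_ud_v(m_u^TG'm_v)^2=\|K^{1/2}G'K^{1/2}\|_F^2\le n(2\varepsilon^{-1/4}/\eta)^2 .$$
By Cauchy–Schwarz and (8),
$$\sum_{e=uv}c_e|m_u^TG'm_v|\le2\varepsilon^{1/4}n/\eta\le2\xi n/\eta^2 .$$
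Since $G''\succeq0$, we also have
$$\sum_{e=uv}c_e|m_u^TG''m_v|\le\tfrac12\operatorname{tr}(KG'')\le2\xi n/\eta^2 .$$
Therefore
$$\sum_{e=uv}c_e\big(\|r_e\|_G^2+|m_u^TGm_v|\big)\le38\,\xi n/\eta^2 .$$
An edge that violates the definition for this sign contributes more than $\eta^3c_e\ell_e\ge\eta^4n/|E|$ to the sum. Counting both signs, at most $76\,\xi\eta^{-6}|E|$ edges are not good. By (i) and (ii), this is at most $76\eta^2n/\varepsilon^2\le\eta n/\varepsilon^2$. ∎

**Lemma B.4.** *Let $s\in\Omega$, and let $T\subseteq E_1$ consist of more than $6n/\eta$ good edges. Then there is a unit vector $y$ supported on $T$ such that $s+\tau y$ satisfies (5) for all $\tau$, and*
$$\frac{d^2}{d\tau^2}\Psi(s+\tau y)\Big|_{\tau=0}\le-\frac2{|E|}.$$

*Proof.* We suppress the sign where possible. Let $B_e=\pm A_e+(1-2s_e)S_e$. Then
$$M(s+\tau y)=M(s)-\tau B(y)+\tau^2S(y),\qquad B(y)=\sum_ey_eB_e,\quad S(y)=\sum_ey_e^2S_e .$$

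*(a) A single good edge.* We claim that every good edge $e=uv\in E_1$ satisfies
$$(1+\eta)B_eGB_e\preceq(1-\eta)S_e . \tag{10}$$
Fix a vector $z$, and put $\alpha=q_{uv}^Tz$, $\alpha'=q_{vu}^Tz$ and $\beta=b_{uv}^Tz$. Substituting $b_{uv}=m_u-m_v+r_{uv}$ gives
$$Y_ez=\alpha m_u+\alpha'm_v+\beta r_{uv}.$$
By (9), goodness and $\ell_e\ge x_u+x_v$,
$$\begin{aligned}\|\alpha m_u+\alpha'm_v\|_G^2&\le(1+\eta)(x_u\alpha^2+x_v\alpha'^2)+\eta\ell_e(\alpha^2+\alpha'^2)\\&\le(1+\eta)\ell_e\,z^TQ_ez .\end{aligned}$$
Also $\|\beta r_{uv}\|_G^2\le\eta^3\ell_e\beta^2\le\eta^2\ell_e\,z^TQ_ez$. Since $t_e\ell_e=\varepsilon^2$, the triangle inequality yields
$$\|A_ez\|_G\le(1+\tfrac32\eta)(t_e\,z^TQ_ez)^{1/2}.$$

Next, $q_{uv}=r_{uv}-m_v$ and $q_{vu}=-r_{uv}-m_u$ have squared $G$-norm at most $1.1\ell_e$, while $\|b_e\|_G^2\le5\ell_e$. Hence $\operatorname{tr}(Q_eG)\le2\ell_e$, and
$$\|S_ez\|_G^2\le\operatorname{tr}(S_eG)\,z^TS_ez\le4\varepsilon^2t_e\,z^TQ_ez .$$
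As $2\varepsilon\le\eta/2$, we conclude that $B_eGB_e\preceq(1+2\eta)^2t_eQ_e$. Now (10) follows from $(1+\eta)(1+2\eta)^2\le(1-\eta)(1+7\eta)$.

*(b) Second-order terms.* Define
$$W_u=\pi_uGm_um_u^TG,\qquad W_0=n^{-1}\eta^{1+\eta}(1+\eta)G^{2+\eta}.$$
We claim that, for each $j\in V\cup\{0\}$, the coefficient of $\tau^2$ in $F_j(s+\tau y)$ is at most
$$\operatorname{tr}\big[W_j\{(1+\eta)B(y)GB(y)-S(y)\}\big]. \tag{11}$$
Write $B=B(y)$ and $S=S(y)$. The coefficient of $\tau^2$ in the resolvent is $GBGBG-GSG$, which proves the claim for $j\in V$.

For $j=0$, use an eigenbasis of $G$, with eigenvalues $g_i$. By the Daleckii–Krein formula (Bhatia, 1997, Chapter V), the coefficient of $\tau^2$ in $\operatorname{tr}(M^{-1-\eta})$ is
$$(1+\eta)\Big\{\frac12\sum_{i,k}B_{ik}^2\,g_ig_k\frac{g_i^{2+\eta}-g_k^{2+\eta}}{g_i-g_k}-\operatorname{tr}(G^{2+\eta}S)\Big\},$$
where the quotient is read as a derivative when $g_i=g_k$. The quotient equals $2+\eta$ times the average of the convex function $g^{1+\eta}$ between $g_i$ and $g_k$. It is therefore at most $(1+\eta/2)(g_i^{1+\eta}+g_k^{1+\eta})$. So the first term in braces is at most $(1+\eta/2)\operatorname{tr}(G^{2+\eta}BGB)$, which proves (11).

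*(c) Choice of direction.* Let $W^\pm=\sum_jp(F_j^\pm)^{p-1}W_j^\pm$, which is positive definite because of the term $j=0$. For $y\in\mathbb R^T$, put
$$H(y)=(1+\eta)\sum_\pm\operatorname{tr}\{W^\pm B^\pm(y)G_\pm B^\pm(y)\},\qquad\sigma_e=\sum_\pm\operatorname{tr}(W^\pm S_e)>0 .$$
The quadratic form $H$ is positive semidefinite. By (10), its diagonal entries are at most $(1-\eta)\sigma_e$. In the coordinates $\sigma_e^{1/2}y_e$ its trace is thus at most $(1-\eta)|T|$, so at least $\eta|T|$ of its eigenvalues are at most 1. Consequently,
$$H(y)\le\sum_e\sigma_ey_e^2$$
on a subspace of dimension at least $\eta|T|>6n\ge3n+3$.

Preserving (5) imposes at most $n+1$ homogeneous linear conditions on $y$. Requiring the first derivative of every $F_j^\pm$ along $y$ to vanish imposes at most $2n+2$ more. Some unit vector $y$ in the subspace satisfies all of them. For this $y$, (11) and the chain rule bound the coefficient of $\tau^2$ in $\Psi(s+\tau y)$ by
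$$H(y)-\sum_e\sigma_ey_e^2-\frac1{|E|}\le-\frac1{|E|}.\qquad∎$$

**Theorem B.5.** *Under (i) and (ii), the update $a^{(1)}$ in (6) is a $(1+12\eta)\varepsilon$-sparsifier of $a^{(0)}$. It has the same weighted degrees as $a^{(0)}$ and at most $(2+8\eta)n/\varepsilon^2$ edges.*

*Proof.* The minimizer $\hat s$ exists by Lemma B.2. That lemma and $L_c\preceq L_{a^{(0)}}$ give the error bound, and (5) gives the degrees.

Suppose that more than $6n/\eta$ good edges had $0<\hat s_e<1$. Lemma B.4 would give a direction of negative curvature that is feasible with either sign, contradicting minimality. The support of $a^{(1)}$ therefore consists of:

- edges outside $E_1$ or with $\hat s_e=1$, of which there are at most $(2+6\eta)n/\varepsilon^2$ by (4) and (5);
- edges with $0<\hat s_e<1$, of which there are at most $6n/\eta+\eta n/\varepsilon^2$ by Lemma B.3;
- at most $n/\varepsilon$ trimmed edges.

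Since $6/\eta+1/\varepsilon\le\eta/\varepsilon^2$, the size bound follows. ∎

### B.3 Computation and Proof of Theorem 3.1

A global minimizer is not needed if the degrees may change slightly.

**Lemma B.6.** *Under (i) and (ii), a $(1+13\eta)\varepsilon$-sparsifier of $a^{(0)}$ with at most $(2+9\eta)n/\varepsilon^2$ edges can be found deterministically in time polynomial in $n$ and $1/\varepsilon$.*

*Proof.* Here "polynomial" means bounded by a fixed polynomial in $n$ and $1/\varepsilon$. The quantities $p$, $1/\eta$ and $t_e/c_e\le\varepsilon^2|E|/(\eta n)$ are polynomial. Since $c_e\|b_e\|^2\le1$ and $c_{uv}\|m_u\|^2\le\|K\|$, so are $\|A_e\|$ and $\|S_e\|$. On $\Omega$ we have $\|G_\pm\|\le2n/\eta$.

Within an inverse polynomial distance of any $s\in\Omega$, the matrices $M_\pm$ therefore change by at most a factor $1\pm1/p$. Each $(F_j^\pm)^p$ then grows by at most a constant factor. It follows that the third derivatives of $\Psi$ along unit vectors are bounded there by a polynomial $\Lambda$. For $F_0^\pm$, this can be seen by differentiating the representation $M^{-1-\eta}\propto\int_0^\infty z^{-\eta}(M+zI)^{-2}dz$.

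Fix an inverse polynomial step $\tau$, smaller than this distance, such that
$$\tau\le\frac1{\Lambda|E|},\qquad\tau\le\frac\eta4,\qquad\tau\max_e\frac{t_e}{c_e}\le\eta\varepsilon .$$
Start from $s^0$. While more than $6n/\eta$ good edges have $\tau\le s_e\le1-\tau$, compute the vector $y$ of Lemma B.4 for those edges by linear algebra. Then move to whichever of $s\pm\tau y$ has the smaller value of $\Psi$. By Taylor's theorem, $\Psi$ falls by at least
$$\frac{\tau^2}{|E|}-\frac{\Lambda\tau^3}6\ge\frac{\tau^2}{2|E|}.$$
The iterates stay in $\Omega$, and since $0\le\Psi\le2n+3$, the procedure stops after polynomially many moves.

Finally, set every coordinate below $\tau$ to zero. This adds at most $\eta\varepsilon$ to the error. At most $\sum_es_e^0/(1-\tau)$ coordinates exceed $1-\tau$. The count in the proof of Theorem B.5 thus grows by at most $\eta n/\varepsilon^2$. ∎

*Proof of Theorem 3.1.* We use two published results. For $0<\gamma<1$, BSS compute a $\gamma$-sparsifier with at most $4n/\gamma^2$ edges in deterministic polynomial time. Jambulapati et al. (2024) show that a degree-preserving $\gamma$-sparsifier with at most $C_0n/\gamma^2$ edges exists, for an absolute constant $C_0$.

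Write $\bar\varepsilon$ for the target error, and set
$$\eta=\frac{44\log\log(1/\bar\varepsilon)}{\log(1/\bar\varepsilon)},\qquad\varepsilon=\frac{\bar\varepsilon}{1+15\eta}.$$
For small $\bar\varepsilon$, we have $\eta\le\min(1/100,1/C_0)$ and $44\eta^{-1}\log(1/\eta)\le\log(1/\bar\varepsilon)$. Thus (i) holds. Either initial fit, taken with $\gamma=\eta\varepsilon$, satisfies (ii).

Apply Lemma B.6 to the BSS fit, or Theorem B.5 to the degree-preserving fit. The error relative to the input graph is at most
$$(1+\eta\varepsilon)\{1+(1+13\eta)\varepsilon\}-1\le(1+15\eta)\varepsilon=\bar\varepsilon .$$
The number of edges is at most
$$(2+9\eta)(1+15\eta)^2\,n/\bar\varepsilon^2\le(2+80\eta)\,n/\bar\varepsilon^2.\qquad∎$$

### B.4 Proof of Proposition 3.2

We count closed walks, in the style of Hoory (2005). Give each edge of $K_{n/2,n/2}$ weight $2/n$. Its Laplacian has unit diagonal and eigenvalues $0$, $2$ and $1$, the last with multiplicity $n-2$.

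Let $w$ be an $\varepsilon$-sparsifier with $\bar dn/2$ edges, adjacency matrix $A$ and degree matrix $D$, both acting on $\mathbb R^n$. Its weighted degrees lie in $[1-\varepsilon,1+\varepsilon]$. The two Laplacians differ by at most $2\varepsilon$ in norm, so $w_{uv}\le2\varepsilon+2/n\le3\varepsilon$ for large $n$.

All but two eigenvalues of $D-A$ lie in $[1-\varepsilon,1+\varepsilon]$. Since the graph is bipartite, $D+A$ has the same spectrum. Subtracting shows that $A$ is the sum of a matrix of norm at most $\varepsilon$ and a matrix of rank at most 4. As $\|A\|\le2$, every integer $h\geq1$ satisfies
$$\operatorname{tr}(A^{2h})\le n\varepsilon^{2h}+4^{h+1}. \tag{12}$$

Fix a rooted plane tree with $h$ edges. Map its root to a vertex drawn in proportion to weighted degree. Map each child by one step of the weighted random walk from the image of its parent. Let $w_1,\dots,w_h$ be the weights of the image edges.

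By stationarity, $\mathbb E(1/w_i)\le\bar d/(1-\varepsilon)$. The event $\mathcal I$ that the map is injective has probability $1-O_h(\varepsilon)$, because all transition probabilities are $O(\varepsilon)$. Hölder's inequality gives
$$\mathbb P(\mathcal I)^{h+1}\le\mathbb E\Big(1_{\mathcal I}\prod_iw_i\Big)\prod_i\mathbb E(1/w_i).$$
Each map has probability at most $\{1+O_h(\varepsilon)\}n^{-1}\prod_iw_i$. Hence the sum of $\prod_iw_i^2$ over injective maps is at least $\{1-O_h(\varepsilon)\}n\bar d^{-h}$.

Depth-first traversal turns distinct pairs of a tree and an injective map into distinct closed walks of length $2h$. The number of trees is the Catalan number $\mathrm{Cat}_h$, so (12) gives
$$\varepsilon^{2h}+4^{h+1}/n\ge\{1-O_h(\varepsilon)\}\,\mathrm{Cat}_h\,\bar d^{-h}.$$
Since $\mathrm{Cat}_h^{1/h}\to4$, choosing $h$ large, then $\varepsilon$ small, and then $n$ large yields $\bar d\ge(4-2\gamma)/\varepsilon^2$. ∎
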